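\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\numberwithin{equation}{section}

\def\SS{{\mathbb S}}
\def\RR{{\mathbb R}}
\def\cR{{\mathcal R}}
\def\cL{{\mathcal L}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}

\title[Finiteness of non-negatively curved shrinking Ricci solitons]{Finiteness of non-negatively curved\\ shrinking Ricci solitons in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that compact four-dimensional shrinking Ricci solitons with non-negative sectional curvature satisfy universal bounds on curvature, diameter and injectivity radius. No pinching and no lower bound on the entropy is assumed. These solitons therefore form a compact moduli space, with finitely many diffeomorphism types, Gaussian densities and deformation classes.
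\end{abstract}

\maketitle

\centerline{\bf AMS subject classification: 53C24, 53C25, 53E20}

\section{Introduction}

This paper concerns the class of all four-dimensional shrinking Ricci solitons with non-negative sectional curvature. By a {\em shrinker} we mean a complete connected Riemannian manifold $(M,g)$ with a smooth function $f$ and a constant $\lambda>0$ such that
$$
Ric+\nabla^2 f=\lambda\, g\,.
$$
Shrinkers include the Einstein manifolds of positive scalar curvature, and they model the finite time singularities of the Ricci flow. We write $Sec$ for the sectional curvature and $R$ for the scalar curvature.

For Einstein four-manifolds, the work of M. Gursky and C. LeBrun \cite{gl} and of D. Yang \cite{yang} has recently been followed by that of L. Cheng \cite{cheng} and of M. Gursky and A. Malchiodi \cite{gm}. According to the preprints \cite{oa1,oa2}, an Einstein four-manifold with $R>0$ and $Sec\geq0$ is covered by $\SS^4$, $\mathbb{CP}^2$ or $\SS^2\times\SS^2$ with its symmetric metric.

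Much less is known for solitons. Four-dimensional shrinkers have been classified when the curvature operator is non-negative (A. Naber \cite{naber}) and when the isotropic curvature is non-negative (X. Li, L. Ni and K. Wang \cite{lnw}). By a theorem of O. Munteanu and J. Wang \cite{mw}, the non-compact ones with $Sec\geq 0$ are $\RR^4$ and the quotients of $\SS^3\times\RR$ and $\SS^2\times\RR^2$. G. Catino \cite{cat} asked, for a given $\eps>0$, whether a non-Einstein shrinker can satisfy $Sec\geq\eps R$. He gave an elliptic argument excluding this for $\eps=\frac1{24}$, a case also covered by S. Brendle and R. Schoen \cite{bs}. X. Cao and J.-Y. Wu \cite{cw} extended the argument, for $\eps>\frac1{24}$, to the second Ricci curvature. Other pinching conditions are treated in \cite{crw}.

We show that, for all $\eps\geq0$ together, the compact examples fall into finitely many deformation classes. This is a consequence of the following estimates.

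\begin{teo}\label{t-main}
There is a universal constant $C$ such that every compact four-dimensional shrinker with $Sec\geq0$ satisfies
$$
Ric\geq \frac{\lambda}{C}\,g\,,\qquad |Rm|\leq C\lambda\,,\qquad \frac{1}{C\sqrt\lambda}\leq \inj(M)\leq\diam(M)\leq \frac{C}{\sqrt\lambda}\,.
$$
The same holds if $Sec\geq0$ is weakened to non-negativity of the second Ricci curvature, that is,
\begin{equation}\label{ric2}
Sec(e_1,e_2)+Sec(e_1,e_3)\geq0\qquad\text{for all orthonormal }e_1,e_2,e_3\,.
\end{equation}
\end{teo}

From now on we normalize so that $\lambda=\frac12$ and $R+|\nabla f|^2=f$. The Gaussian density is then $\Theta=(4\pi)^{-2}\int e^{-f}dV$, and $\log\Theta$ is Perelman's entropy.

\begin{teo}\label{t-fin}
The isometry classes of compact four-dimensional shrinkers satisfying \eqref{ric2} form a compact space in the smooth topology. They realize finitely many diffeomorphism types and finitely many Gaussian densities. There are finitely many of them such that every other one is joined to one of these, after a diffeomorphism, by a path of shrinkers.
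\end{teo}

Combined with \cite{oa1,oa2}, this gives a uniform gap between the symmetric examples and any others.

\begin{cor}\label{c-gap}
There is $\delta_0>0$ such that a compact four-dimensional shrinker with $Sec\geq0$ and $\int|Ric-\frac R4g|^2dV\leq\delta_0$ is covered by the symmetric space $\SS^4$, $\mathbb{CP}^2$ or $\SS^2\times\SS^2$.
\end{cor}

These results fall short of a classification. We do not decide whether a non-Einstein compact example exists, and our constants are not explicit.

The compactness theorems of R. Haslhofer and R. M\"uller \cite{hm} and of H. Li, Y. Li and B. Wang \cite{llw} assume a lower entropy bound and allow non-compact limits. The diameter estimate of \cite{mw2} depends on the injectivity radius. In Theorem \ref{t-main} all such bounds are conclusions. For Einstein metrics the theorem follows at once from the theorems of Myers, Chern--Gauss--Bonnet and Cheeger. For solitons it already fails on orbifolds: the products of $\SS^2$ with the teardrop solitons of \cite{wu} have $Sec\geq0$, and their curvature is unbounded as the order of the cone point grows.

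We argue by contradiction, with a sequence of shrinkers whose diameters diverge. Near the minimum of $f$ the curvature approaches that of $\RR^4$, $\SS^2\times\RR^2$ or $\SS^3\times\RR$. In the first two cases we rule out collapse, so that known rigidity theorems apply. The third case is the main difficulty. The solitons may contain necks $(\SS^3/\Gamma)\times[-r,r]$ with $|\Gamma|\to\infty$, and the rigidity theorems for a fixed cylinder \cite{lw,cm,lz} do not cover these. Such a neck could end abruptly, with a short circle closing up like a cigar, and the effect at its centre would be exponentially small. We show that \eqref{ric2} determines the sign of this effect, and that this sign is incompatible with the evolution of $|Rm|^2/R^2$.

That quotient goes back to G. Huisken \cite{hui} and C. Margerin \cite{mar}. The use of pinching functions on an almost cylindrical shrinker is taken from Y. Li and B. Wang \cite{lw}. Weighted estimates that improve closeness to a cylinder also appear in the work of T. Colding and W. Minicozzi \cite{cm}.

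\section{Pointwise curvature estimates}

Our convention is that $K_{ij}=R_{ijij}$ is the sectional curvature in an orthonormal frame, and $R_{ik}=R_{ijkj}$. The eigenvalues of $Ric$ are $\lambda_1\leq\dots\leq\lambda_4$, with orthonormal eigenvectors $e_1,\dots,e_4$, and we set
$$
u=\lambda_1\,,\qquad H=|Ric|^4-R\,R_{ijkl}R_{ik}R_{jl}\,.
$$
The letters $c,C$ denote positive constants, which are universal unless a dependence is indicated. Part (ii) of the next statement is the mechanism behind the compactness theorems of \cite{mw,ln}.

\begin{prop}\label{p-alg}
A four-dimensional curvature tensor satisfying \eqref{ric2} has $Ric\geq0$ and $|Rm|\leq CR$. Moreover:
\begin{itemize}
\item[(i)] $|K_{1j}|\leq u$ and $|R_{1jkl}|\leq C\sqrt{uR}$.
\item[(ii)] $\sum_jK_{1j}\lambda_j\geq0$.
\item[(iii)] $H\geq-CuR^3$. If $u=H=0$, then $Rm$ is a non-negative multiple of the curvature tensor of $\SS^3\times\RR$ or of $\SS^2\times\RR^2$.
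\end{itemize}
\end{prop}

\begin{proof}
If three numbers have non-negative pairwise sums, each is at most their total in absolute value. Hence
$$
|Rm(x,y,x,y)|\leq Ric(x,x)\,|y|^2\qquad\text{for all }x,y\,.
$$
This gives $Ric\geq0$, $|Rm|\leq CR$ and $|K_{1j}|\leq u$. Take $x=e_1\pm sz$, where $z\perp e_1$ is a unit vector and $s>0$. Subtracting, we get
$$
2s\,|Rm(e_1,y,z,y)|\leq(u+s^2R)|y|^2.
$$
Optimizing in $s$ and polarizing in $y$, we see that $S_{jkl}=R_{1jkl}+R_{1lkj}$ is $O(\sqrt{uR})$. The first Bianchi identity gives $3R_{1jkl}=S_{jkl}-S_{jlk}$, and (i) follows.

For (ii) we may assume $K_{1l}=-k<0$, where $\{i,j,l\}=\{2,3,4\}$. Then $K_{1i},K_{1j}\geq k$, so
$$
\sum_mK_{1m}\lambda_m\geq k(\lambda_i+\lambda_j-\lambda_l)=k\big((K_{1i}+K_{ij})+(K_{1j}+K_{ij})+k\big)\geq0\,.
$$

Finally, $2K_{ij}=\lambda_i+\lambda_j-\lambda_l+O(u)$ for $\{i,j,l\}=\{2,3,4\}$. Summing cyclically over these indices, we find
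$$
H=\sum\lambda_i^2(\lambda_i-\lambda_j)(\lambda_i-\lambda_l)+O(uR^3)\,.
$$
The sum is Hamilton's polynomial \cite{ham3}. By Schur's inequality it is non-negative, and it vanishes only if $(\lambda_2,\lambda_3,\lambda_4)$ has the form $(a,a,a)$ or $(0,a,a)$. If $u=0$, then by (i) $Rm$ is a three-dimensional curvature tensor, so it is determined by $Ric$. This proves (iii).
\end{proof}

Next we work near the curvature of $\SS^3\times\RR$. Let $\cR$ be the curvature operator, normalized to be the identity on the unit sphere. With respect to $\Lambda^2=\Lambda^+\oplus\Lambda^-$ write, as in \cite{ham4},
$$
\cR=\begin{pmatrix}A_+&B\\B^t&A_-\end{pmatrix},\qquad
Q(\cR)=\begin{pmatrix}A_+^2+2A_+^\#+BB^t&A_+B+BA_-+2B^\#\\ *&A_-^2+2A_-^\#+B^tB\end{pmatrix}.
$$
Here $Q(\cR)$ is symmetric, $\#$ denotes the cofactor matrix, and $\tr A_\pm=3\kappa$ with $\kappa=R/12$. The curvature operators of $\SS^3\times\RR$ are those with $A_\pm=\kappa I$ and $B/\kappa\in SO(3)$. For $R>0$ let $\delta$ be the distance of $\cR/\kappa$ from the set $\{A_\pm=I,\ B\in SO(3)\}$, and put
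$$
w=12-\frac{|\cR|^2}{\kappa^2}\,,\qquad
P=\frac{1}{\kappa^4}\Big(\big(3\kappa^2+\tfrac13|B|^2\big)|\cR|^2-\kappa\,\langle Q(\cR),\cR\rangle\Big).
$$
The functions $\delta$, $w$ and $P$ are scale invariant and do not depend on the orientation.

\begin{prop}\label{p-cyl}
If $\delta$ is sufficiently small, then
$$
P\geq c\,\delta^2\,,\qquad |w|\leq C\delta\,,\qquad \Big|w-\frac{4u}{\kappa}\Big|\leq C\delta^2\,.
$$
\end{prop}

\begin{proof}
Assume $\kappa=1$ and write $A_\pm=I+W_\pm$. Choose bases in which $B=yI+S$, with $S$ diagonal and trace-free. Then $\delta^2$ is comparable to $(1-y)^2+|S|^2+|W_+|^2+|W_-|^2$. Since $\tr A_\pm^3+6\det A_\pm=9+9\det W_\pm$, we have
\begin{align*}
\langle Q(\cR),\cR\rangle&=18+6|B|^2+12\det B+9\det W_++9\det W_-\\
&\quad+3\langle W_+,BB^t\rangle+3\langle W_-,B^tB\rangle\,,\\
|\cR|^2&=6+2|B|^2+|W_+|^2+|W_-|^2\,.
\end{align*}
Substituting $|B|^2=3y^2+|S|^2$ and $\det B=y^3-\frac12y|S|^2+\det S$, we obtain
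\begin{align*}
P&=6(1-y)^2+12|S|^2+4|W_+|^2+4|W_-|^2-6\langle W_++W_-,S\rangle+O(\delta^3)\\
&\geq6(1-y)^2+6|S|^2+|W_+|^2+|W_-|^2-C\delta^3\,.
\end{align*}
Moreover $w=12(1-y)+O(\delta^2)$, and the lowest Ricci eigenvalue is $u=3-\tr B=3(1-y)$.
\end{proof}

\section{Formulas and estimates for shrinkers}

Let $(M^4,g,f)$ be a compact shrinker satisfying \eqref{ric2}, and let $p$ be a minimum point of $f$. We have $0<R\leq f$. With $\Delta_f=\Delta-\nabla_{\nabla f}$, the standard identities (see \cite{elm,ham4,mw2}) read
\begin{gather}
\Delta f=2-R\,,\qquad \Delta_ff=2-f\,,\qquad \Delta_fR=R-2|Ric|^2\,,\label{id1}\\
\nabla R=2Ric(\nabla f)\,,\qquad \nabla_iR_{jk}-\nabla_jR_{ik}=-R_{ijkl}\nabla_lf\,,\label{id2}\\
\Delta_fR_{ik}=R_{ik}-2R_{ijkl}R_{jl}\,,\qquad \Delta_f\cR=\cR-2Q(\cR)\,,\label{id3}\\
\Delta_f\nabla Rm=\tfrac32\nabla Rm+Rm*\nabla Rm\,.\label{id4}
\end{gather}
By \cite{cz} and \cite[Lemma 2.1]{hm},
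\begin{equation}\label{growth}
\big|2\sqrt{f}-d(p,\cdot)\big|\leq20\,.
\end{equation}
Also $f(p)=R(p)\leq2$ and $|\nabla\sqrt f|\leq\frac12$, so $f<4$ on $B(p,1)$. Since $|Rm|\leq CR\leq Cf$, Shi's local estimates \cite{shi} for the associated Ricci flow, applied at the scale $(1+f)^{-1/2}$, give
\begin{equation}\label{shi}
|\nabla^kRm|\leq C(k)(1+f)^{1+k/2}\,.
\end{equation}
They require no bound on the injectivity radius.

To allow for collapse we use the measure $d\mu=e^{-f}dV/\Vol B(p,1)$. By \eqref{growth} and the Bishop--Gromov inequality, for $\ell\geq0$ and $0<r\leq1$,
\begin{equation}\label{vol}
\int_{\{f\geq\ell\}}(1+f)^k\,d\mu\leq C(k)\,e^{-0.95\,\ell}\,,\qquad
\frac{\Vol B(x,r)}{\Vol B(p,1)}\geq\frac{c\,r^4}{(1+f(x))^2}\,.
\end{equation}
Suppose that $0\leq F\leq\Lambda$ and $|\nabla F|\leq\Lambda$ on the unit neighbourhood $U$ of $\{f\leq\ell\}$. For $x\in\{f\leq\ell\}$ we have $F\geq F(x)/2$ on the ball of radius $F(x)/2\Lambda$ about $x$. Hence \eqref{vol} implies
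\begin{equation}\label{interp}
\sup_{\{f\leq\ell\}}F^6\leq C(\ell,\Lambda)\int_UF^2\,d\mu\,.
\end{equation}

The operator $\cL=\Delta_f+2\nabla_{\nabla\log R}$ is symmetric with respect to $R^2d\mu$.

\begin{lemma}\label{l-id}
The following formulas hold:
$$
\cL\,\frac{|Ric|^2}{R^2}=2\Big|\nabla\frac{Ric}{R}\Big|^2+\frac{4H}{R^3}\,,\qquad
\cL w=-2\Big|\nabla\frac{\cR}{\kappa}\Big|^2-4\kappa P\,.
$$
\end{lemma}

\begin{proof}
For any tensor $T$ one has $\cL(T/R)=(R\,\Delta_fT-T\,\Delta_fR)/R^2$. Apply this to $Ric$ and to $\cR$, using \eqref{id1}, \eqref{id3} and the trace $\Delta_f\kappa=\kappa-2(3\kappa^2+\frac13|B|^2)$ of the equation for $\cR$.
\end{proof}

By \eqref{id3} and Proposition \ref{p-alg}(ii), the lowest Ricci eigenvalue satisfies
\begin{equation}\label{super}
\Delta_fu\leq u
\end{equation}
in the barrier sense. Therefore, if $\Delta_fb\geq b$ in the barrier sense on a domain and $b\leq u$ on its boundary, then $b\leq u$ on the domain. We deduce a Harnack inequality whose constant grows more slowly than any exponential of $f$.

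\begin{lemma}\label{l-har}
Let $\ell,K\geq1$. If $f(z)\leq\ell$ and $d(x,z)\leq K$, then
$$
u(z)^5\leq e^{C(K)\sqrt\ell}\,u(x)\,.
$$
\end{lemma}

\begin{proof}
In this proof constants depend on $K$, and we may assume $u(z)>0$. On $B(z,2K)$ we have $|\nabla f|\leq C\sqrt\ell$ and $|\nabla u|\leq C\ell^{3/2}$. So $u\geq u(z)/2$ on $B(z,\rho)$, where $\rho=c\,u(z)\ell^{-3/2}\leq\frac12$. As $u(z)\leq\ell$, this settles the case $x\in B(z,\rho)$.

Let $r=d(z,\cdot)$, $\beta=1+\sup_{B(z,2K)}|\nabla f|$ and $\varphi(r)=r^{-4}e^{-\beta r}$. Since $\Delta r\leq3/r$,
$$
\Delta_f\varphi(r)\geq\Big(\frac4r+\beta\Big)\Big(\frac1r+\beta-|\nabla f|\Big)\varphi(r)\geq\varphi(r)\,.
$$
Comparison on $\{\rho\leq r\leq2K\}$ gives $u\geq\frac12u(z)\rho^4\big(\varphi(r)-\varphi(2K)\big)$. For $r\leq K$ the last factor is at least $e^{-C\sqrt\ell}$.
\end{proof}

The second part of the next lemma is a quantitative form of the argument of \cite{mw}.

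\begin{lemma}\label{l-mw}
One has $R\geq R(p)$ on $M$. Moreover, if $u(p)\geq a>0$, then $\diam(M)\leq C(a)$.
\end{lemma}

\begin{proof}
By \eqref{id2}, $R$ does not increase along the flow of $-\nabla f$. Every flow line accumulates at a critical point of $f$, and there $R=f\geq f(p)=R(p)$. This proves the first claim.

By Lemma \ref{l-har} and \eqref{growth}, $u\geq a'$ on $\{f\leq3\}$ for some $a'=a'(a)>0$. On $\{f\geq3\}$ the function $b=a'/(f-2)$ satisfies $\Delta_fb\geq b$, so $u\geq a'/f$ there. Thus $dR/df\geq2a'/f$ along the gradient lines in this set.

Let $f(x)=\ell\geq9$ and follow $-\nabla f$ from $x$. If the line reaches the level $\sqrt\ell$, then $R(x)\geq a'\log\ell$. Otherwise it accumulates at a critical point with $f\geq\sqrt\ell$, and $R(x)\geq\sqrt\ell$. Hence $R\geq4$ outside a ball $B(p,r_0)$, with $r_0=r_0(a)$. Since $\int(2-R)\,dV=0$, it follows that
$$
\Vol M\leq2\Vol B(p,r_0)\,.
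$$
If $d(p,x)=D>r_0$, then $B(p,r_0)$ lies in the annulus of radii $D\pm r_0$ about $x$. By Bishop--Gromov, this annulus has volume at most $(8r_0/D)\Vol M$. So $D\leq16r_0$.
\end{proof}

\section{Shrinkers with large diameter}

In this section and the next we consider a sequence $(M_i,g_i,f_i,p_i)$ of compact four-dimensional shrinkers satisfying \eqref{ric2}. We usually omit the index $i$. A quantity converges {\em locally} if it converges uniformly on $\{f\leq\ell\}$ for every fixed $\ell$. The function
$$
\xi=\delta+\big|R-\tfrac32\big|
$$
measures the distance of the curvature from that of the shrinker $\SS^3\times\RR$.

We need the following known rigidity theorem.

\begin{teo}[\cite{yok,cm,lz}]\label{t-rig}
Suppose that a sequence of shrinkers, based at minimum points of their potentials, converges in the pointed smooth sense to the flat $\RR^4$ or to a finite quotient of $\SS^2\times\RR^2$. Then all but finitely many terms are isometric to the limit.
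\end{teo}

For $\RR^4$ the densities tend to $1$, and this is the gap theorem of T. Yokota \cite{yok}. The case of $\SS^2\times\RR^2$ is due to Colding and Minicozzi \cite{cm}, and that of its quotients to Y. Li and W. Zhang \cite{lz}.

\begin{prop}\label{p-long}
If $\diam(M_i)\to\infty$, then $\xi\to0$ locally along a subsequence.
\end{prop}

\begin{proof}
By Lemma \ref{l-mw}, $u(p)\to0$. By Lemma \ref{l-har}, $u\to0$ locally. Integrate the first formula of Lemma \ref{l-id} against $R^2d\mu$. Proposition \ref{p-alg}(iii) and \eqref{vol} give
\begin{equation}\label{ham}
\int\Big(R^2\Big|\nabla\frac{Ric}R\Big|^2+\frac{2|H|}R\Big)d\mu\leq C\int uR^2\,d\mu\longrightarrow0\,.
\end{equation}
By \eqref{shi} and \eqref{interp}, $H/R\to0$ locally. So every limit of curvature tensors, at points where $f$ stays bounded, is one of the tensors in Proposition \ref{p-alg}(iii).

As $\nabla^2f(p)\geq0$, we may assume that $\lambda_4(p)$ converges to a limit which is at most $\frac12$. Suppose first that the limit is smaller than $\frac12$. By \eqref{shi}, $f$ is then strictly convex on a ball of fixed radius about its minimum point $p$. This ball contains no geodesic loop based at $p$, so $\inj(p)$ is bounded below. A subsequence converges smoothly to a non-compact shrinker with $Sec\geq0$ and with $Ric<\frac12g$ at the base point. By \cite{mw} and the classification in dimensions two and three \cite{ccz}, such a shrinker is $\RR^4$. Since the $M_i$ are compact, this contradicts Theorem \ref{t-rig}.

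Hence $\lambda_4(p)\to\frac12$, and we may assume $R(p)\to R_0$ with $R_0\in\{1,\frac32\}$. By Lemma \ref{l-mw}, $R\geq R_0-o(1)$ everywhere. Since balls are connected, $Rm/R$ approaches the same model on every fixed ball about $p$. The model is $\SS^2\times\RR^2$ if $R_0=1$, and $\SS^3\times\RR$ if $R_0=\frac32$. In both cases $2|Ric|^2-R^2/R_0\to0$ locally. Integrating the equation for $R$ in \eqref{id1}, we obtain
$$
\int R\,(R-R_0)\,d\mu\longrightarrow0\,.
$$
Together with $R\geq R_0-o(1)$ and \eqref{interp}, this shows that $R\to R_0$ locally. If $R_0=\frac32$, we are done.

It remains to exclude $R_0=1$. We show that in this case the sequence does not collapse. By \eqref{ham}, \eqref{interp} and interpolation with \eqref{shi}, both $\nabla Ric$ and $\nabla^2Ric$ tend to zero locally. On $D=\{f\leq2\}$ let $\Pi$ be the orthogonal projection onto the span of $e_1,e_2$, and let $V=\Pi\nabla f$. For large $i$ these are smooth. The soliton equation and \eqref{id2} give
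$$
V=\nabla f+o(1)\,,\qquad \nabla V=\tfrac12\Pi+o(1)\,,\qquad\nabla^2V=o(1)\,.
$$

Let $Z\subset D$ be the zero set of $V$. It contains $p$, and $f=R+|\nabla f|^2\to1$ on $Z$. As a section of the image of $\Pi$, the field $V$ vanishes transversally. So $Z$ is a closed surface in the interior of $D$. Its tangent planes approach $\ker\Pi$ and its second fundamental form tends to zero. Its Gauss curvature therefore tends to $\frac12$, and $\chi(Z)\geq1$.

The field $V$ points outwards along $\partial D$, and $\nabla_V|V|^2\geq\frac12|V|^2$. Hence the flow of $-V$ converges uniformly and defines a deformation retraction of $D$ onto $Z$. On $\partial D$ we have $|\nabla f|\to1$, so $\partial D$ has bounded second fundamental form and
$$
\mathrm{Area}(\partial D)\leq2\int_D\Delta f\,dV\leq4\Vol D\,.
$$
The Chern--Gauss--Bonnet formula with boundary now gives $1\leq\chi(D)\leq C\Vol D$. By \eqref{growth}, \eqref{shi} and \cite{cgt}, $\inj(p)$ is bounded below. A subsequence converges smoothly to a non-compact shrinker with the curvature of $\SS^2\times\RR^2$, hence to a finite quotient of it. This again contradicts Theorem \ref{t-rig}.
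\end{proof}

\section{Non-existence of long necks}

The next proposition is the main step. Its proof uses no lower bound on the volume.

\begin{prop}\label{p-neck}
There is no sequence of compact four-dimensional shrinkers satisfying \eqref{ric2} along which $\xi\to0$ locally.
\end{prop}

\begin{proof}
Suppose that such a sequence exists. All assertions below hold for large $i$. Fix a universal $\eps_0>0$ so small that, wherever $\xi\leq\eps_0$, Proposition \ref{p-cyl} applies and
$$
1.4\leq R\leq2\,,\qquad u\leq0.1\,,\qquad0.4\leq\lambda_2\leq\lambda_4\leq0.6\,.
$$
At such points $|\nabla f|^2\geq f-2$. By \eqref{id4}, $\Delta_f|\nabla Rm|\geq-C_0|\nabla Rm|$ at those of them where $\nabla Rm\neq0$. Put $m=C_0+1$. From \eqref{id1},
\begin{equation}\label{barr}
\Delta_ff^m\leq\Big(-m+\frac{m(m+1)}f\Big)f^m\,,\qquad
\Delta_fe^{\beta f}=\beta\big(2-R+(\beta-1)|\nabla f|^2\big)e^{\beta f}\,.
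\end{equation}
So we can fix $\ell_0\geq4$ such that $b=f^m$ and $b=e^{0.9f}$ both satisfy $\Delta_fb+C_0b<0$ on $\{\xi\leq\eps_0,\ f\geq\ell_0\}$.

Index the components of the regular level set $\{f=\ell_0\}$ by $j$. Move the $j$-th one by the flow of $\nabla f/|\nabla f|^2$. This produces components $\Sigma^j_\ell$ of $\{f=\ell\}$, and the flow continues as long as $\xi\leq\eps_0$ on them. Since $M$ is compact, there is a first level $L_j$ at which $\Sigma^j_{L_j}$ contains a point with $\xi=\eps_0$. There is at least one component, because $u\geq\frac12$ at a maximum point of $f$. Set
$$
L=\min_jL_j\,,\qquad\ell_j=\min\{L_j,2L\}\,,\qquad N_j=\bigcup_{\ell_0\leq\ell\leq\ell_j}\Sigma^j_\ell\,,\qquad\Omega=\{f\leq\ell_0\}\cup\bigcup_jN_j\,.
$$
Then $L\to\infty$, and $\xi\leq\eps_0$ on $\Omega$. We call $N_j$ {\em short} if $L_j\leq2L$.

\medskip
\noindent{\em Step 1: exponential decay away from $\partial\Omega$.} A geodesic from $p$ to a point outside $\Omega$ crosses $\partial\Omega$, where $f\geq L$. By \eqref{growth}, $f\geq(\sqrt L-20)^2$ outside $\Omega$. Integrate the second formula of Lemma \ref{l-id} against $R^2d\mu$. Since $P\geq c\delta^2$ on $\Omega$ and $|P|\leq C$ on $M$, we get from \eqref{vol}
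$$
\int_\Omega\Big(\Big|\nabla\frac{\cR}\kappa\Big|^2+\delta^2\Big)d\mu\leq C\int_{M\setminus\Omega}f^3\,d\mu\leq Ce^{-0.9L}\,.
$$
The contracted Bianchi identity can be written as
$$
R\,\mathrm{div}\frac{Ric}R=\Big(\frac12g-\frac{Ric}R\Big)(\nabla R)\,.
$$
On $\Omega$ we have $Ric/R\leq\frac37g$, and therefore $|\nabla Rm|\leq C|\nabla(\cR/\kappa)|$. Now \eqref{interp} yields
\begin{equation}\label{core}
|\nabla Rm|+\delta\leq Ce^{-0.15L}\qquad\text{on }\{f\leq\ell_0\}\,.
\end{equation}

By \eqref{core} and \eqref{shi}, the function
$$
b=Ce^{-0.15L}f^m+CL^{3/2}e^{0.9(f-\ell_j)}
$$
dominates $|\nabla Rm|$ on $\partial N_j$. As $\Delta_fb+C_0b<0$, the quotient $|\nabla Rm|/b$ has no positive interior maximum. So $|\nabla Rm|\leq b$ on $N_j$. The gradient lines of $f$ in $N_j$ have length $O(\sqrt L)$, and $|\nabla\delta|+|\nabla R|\leq C|\nabla Rm|$. Integrating along them, we obtain on $N_j$
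\begin{equation}\label{decay}
|\nabla Rm|+\delta\leq E\,,\qquad\xi\leq E+o(1)\,,\qquad E:=L^C\big(e^{-0.15L}+e^{0.9(f-\ell_j)}\big)\,.
\end{equation}

\medskip
\noindent{\em Step 2: a neck ends only where $u$ is not exponentially small.} We claim that, if $N_j$ is short, then
\begin{equation}\label{end}
u\geq e^{-0.01L}\qquad\text{on }\Sigma^j_{L_j}\,.
\end{equation}

Let $\Sigma=\Sigma^j_{L_j-\sqrt L}$, and let $T$ be the closed region between $\Sigma$ and $\Sigma^j_{L_j}$. On $\Omega$ the eigenvalue $u$ is simple. Let $\tau$ be the component of $\nabla f$ orthogonal to $e_1$. On $\Sigma$ we have $\xi=o(1)$ and $\nabla R=o(1)$ by \eqref{decay}, and so $\tau=o(1)$ by \eqref{id2}. The second fundamental form of $\Sigma$ is $O(L^{-1/2})$. Hence the sectional curvature of $\Sigma$ tends to $\frac14$, and $\diam\Sigma\leq7$ by Myers' theorem. On $T$ we have $|\nabla f|\geq\frac12\sqrt L$, so the gradient lines crossing $T$ have length at most $2$. Thus $\diam T\leq11$.

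Suppose that \eqref{end} fails along a subsequence. By Lemma \ref{l-har}, $u\leq e^{-3\theta L}$ on the unit neighbourhood of $T$, for a fixed $\theta>0$. Call a quantity {\em negligible} if it is $O(e^{-cL})$ on $T$ for some fixed $c>0$.

Consider a geodesic of length $e^{-\theta L}$ starting in $T$. By \eqref{shi}, along it $\lambda_2-u\geq\frac14$, and the third derivative of $u$ is at most $L^C$. Taylor's formula then shows that $\nabla u$ and $\nabla^2u$ are negligible. Hence so is $\Delta_fu$. The second variation formula for a simple eigenvalue, \eqref{id3} and Proposition \ref{p-alg}(ii) give
$$
2\sum_k\sum_{l\geq2}\frac{(\nabla_kR_{1l})^2}{\lambda_l-u}=(\Delta_fRic)(e_1,e_1)-\Delta_fu\leq u-\Delta_fu\,.
$$
Also $\nabla_kR_{11}=\nabla_ku$. So all the components $\nabla_kR_{1l}$ are negligible, and so is $\nabla e_1$. The components of $Rm$ having an index equal to $1$ are negligible by Proposition \ref{p-alg}(i). It follows from \eqref{id2} that
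$$
\nabla_1R_{kl}=\nabla_kR_{1l}-R_{1klq}\nabla_qf
$$
is negligible.

Since $\nabla^2f$ is bounded on $T$ and $\nabla e_1$ is negligible, $|\nabla\tau|\leq C$ on $T$. Hence $|\tau|\leq C$ on $T$, and we can choose the sign of $e_1$ so that $\langle e_1,\nabla f\rangle\geq\frac14\sqrt L$. Take $z\in\Sigma^j_{L_j}$ with $\xi(z)=\eps_0$. The integral curve of $-e_1$ from $z$ stays in $T$ until it reaches $\Sigma$, which happens after length at most $4$. Along this curve $Ric$ is parallel up to a negligible error. So the Ricci eigenvalues at $z$ tend to $0,\frac12,\frac12,\frac12$. Up to a negligible error, $Rm(z)$ is a three-dimensional curvature tensor, which is determined by its Ricci tensor. Therefore $\xi(z)\to0$. This contradiction proves \eqref{end}.

\medskip
\noindent{\em Step 3: a lower bound for $w$ near a short end.} Let $N_j$ be short. On the part of $N_j$ where $f\geq L_j-0.2L$ consider
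$$
b=e^{-0.01L}\big(e^{1.1(f-L_j)}-e^{-0.22L}\big)\,.
$$
By \eqref{barr}, $\Delta_fb\geq b$. Moreover $b=0$ on the inner boundary, and $b\leq u$ on the outer boundary by \eqref{end}. So $u\geq b$ by \eqref{super}. At the level $s_j=L_j-0.1L$, this and \eqref{decay} give
$$
u\geq\tfrac12e^{-0.12L}\,,\qquad\delta^2\leq e^{-0.17L}\,.
$$
Put $a=e^{-0.12L}$. By Proposition \ref{p-cyl} and \eqref{core},
\begin{equation}\label{wb}
w\geq a\quad\text{on }\Sigma^j_{s_j}\,,\qquad\qquad w\leq Ce^{-0.15L}\leq\frac a2\quad\text{on }\{f\leq\ell_0\}\,.
\end{equation}

\medskip
\noindent{\em Step 4: conclusion.} Let $\Omega'$ be obtained from $\Omega$ by removing from each short $N_j$ the part where $f>s_j$. Let $\eta=\min\{1,(2L-f)_+\}$ and $\varphi=(a-w)_+$. Define $\psi=\eta\varphi$ on $\Omega'$ and $\psi=0$ elsewhere. On each component of $\partial\Omega'$ either $\eta=0$ or, by \eqref{wb}, $\varphi=0$. So $\psi$ is Lipschitz on $M$.

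By Lemma \ref{l-id} and Proposition \ref{p-cyl}, $\cL w\leq0$ on $\Omega$. Multiply by $\eta^2\varphi$ and integrate by parts over $\Omega'$. Using \eqref{vol}, we obtain
\begin{equation}\label{up}
\int|\nabla\psi|^2\,d\mu\leq\int_{\Omega'}|\nabla(\eta\varphi)|^2R^2\,d\mu\leq\int_{\Omega'}\varphi^2|\nabla\eta|^2R^2\,d\mu\leq Ce^{-1.9L}\,.
\end{equation}

On the other hand, $\psi\geq a/2$ on $B(p,1)$ by \eqref{wb}, and $\mu(B(p,1))\geq e^{-4}$. Choose $j$ with $L_j=L$ and a point $x\in\Sigma^j_{0.95L}$. The ball $B(x,1)$ lies in $N_j\setminus\Omega'$, so $\psi$ vanishes on it. By \eqref{vol}, $\mu(B(x,1))\geq cL^{-2}e^{-L}$. Since $Ric+\nabla^2f=\frac12g$, the Poincar\'e inequality of Bakry and \'Emery \cite{be} gives
$$
4\mu(M)\int|\nabla\psi|^2\,d\mu\geq\iint\big(\psi(y)-\psi(y')\big)^2d\mu(y)\,d\mu(y')\geq c\,L^{-2}e^{-1.24L}\,.
$$
As $\mu(M)\leq C$ and $L\to\infty$, this contradicts \eqref{up}.
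\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{t-main}]
By Propositions \ref{p-long} and \ref{p-neck}, the compact four-dimensional shrinkers satisfying \eqref{ric2} have uniformly bounded diameter. Then $f\leq C$ by \eqref{growth}, and $|Rm|\leq C$ by \eqref{shi}.

At a maximum point of $f$ we have $u\geq\frac12$, so Lemma \ref{l-har} gives $Ric\geq c\,g$ on $M$. In particular the universal cover of $M$ is compact. Its Euler characteristic is at least $2$, and hence $\chi(M)\geq1$. The Chern--Gauss--Bonnet formula now implies $\Vol M\geq c$. Finally, the bounds on curvature, diameter and volume give $\inj(M)\geq c$ by \cite{cgt}. Rescaling gives the statement for every $\lambda>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-fin}]
By Theorem \ref{t-main}, \eqref{shi} and the soliton equation, every sequence of such shrinkers has a subsequence converging smoothly, together with the potentials and up to diffeomorphisms, to a compact shrinker. The limit again satisfies \eqref{ric2}. This proves compactness and the finiteness of diffeomorphism types.

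F. Podest\`a and A. Spiro \cite{ps} proved that the shrinkers near a given compact one, taken in a slice for the action of the diffeomorphism group, form a real analytic subset of a finite-dimensional real analytic manifold. Such a set is locally connected by piecewise analytic paths. Shrinkers are critical points of the entropy, so $\Theta$ is constant along these paths. By compactness, finitely many such neighbourhoods cover our space, and the remaining claims follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-gap}]
Suppose there is a sequence of counterexamples with $\int|Ric-\frac R4g|^2dV\to0$. By Theorem \ref{t-fin}, a subsequence converges smoothly to a compact Einstein manifold with $R>0$ and $Sec\geq0$. By \cite{oa1,oa2}, its universal cover is $\SS^4$, $\mathbb{CP}^2$ or $\SS^2\times\SS^2$. These three are isolated among shrinkers, by \cite{ham4}, \cite{kr} and \cite{sz} respectively. So the universal covers in the subsequence are eventually isometric to one of them, a contradiction.
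\end{proof}

\end{document}
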